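\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Points of bounded height on abelian varieties\\ over abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\cA{{\mathcal A}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\p{{\mathfrak p}}
\def\kab{k^{\rm ab}}
\def\kc{k^{\rm cyc}}
\def\hh{\hat h}
\def\vol{{\rm vol}}
\def\one{{\mathbf 1}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\qed{\hfill q.e.d.}

\begin{document}

\maketitle

A projective variety has only finitely many points of bounded height over a number field $k$. This theorem of Northcott fails over the maximal abelian extension $\kab$ of $k$, since the numbers $1+\zeta$, with $\zeta$ a root of unity, have bounded height. For an abelian variety $A$ over $k$ it is less clear what to expect. The group $A(\kab)$ can have infinite rank \cite{FJ}. It contains no non-torsion point of very small height \cite{BS}, but this leaves room for infinitely many points below a larger bound. Mello and Sha \cite{MS} conjectured that every elliptic curve has an infinite set of points of bounded height over $\kab$.

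We show that the opposite is true. Our main result (Theorem~1) is that, for any abelian variety $A$ over $k$, {\it the points of $A(\kab)$ of bounded N\'eron--Tate height form a finite number of classes modulo torsion}. It follows (Theorem~2) that $A$ has only finitely many points of bounded height over the field $\kc$ generated by all roots of unity. It also follows that the conjecture of Mello and Sha is false for every elliptic curve without complex multiplication over $k$.

Each prime $p$ imposes a congruence between a point of $A(\kab)$ and one of its conjugates, through Frobenius or through inertia. One such congruence gives the known lower bounds for the height. We want to add up the contributions of many primes, which are of size $(\log p)/p$. To this end we view many conjugates of a point as a single point of a power of $A$, and we approximate the limit height of a sequence of such points by an arithmetic intersection number. The Hodge index theorem then makes the contributions of distinct primes orthogonal (Proposition~1).

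The resulting inequality involves, besides the height, a second quadratic form $q$. This is a geometric degree, and we have no control over it. We get around this with a stable form of the height gap (Proposition~2): the gap persists for any rational combination of conjugates that is close, in the sense of $q$, to a point congruent to zero at one fixed prime. It then remains to construct such combinations with small height. If many primes ramify, we use Fourier analysis on a product of inertia groups. If many do not, we use the characteristic polynomial of Frobenius.

Section~1 reviews earlier work. Section~2 recalls the Arakelov theory we need, and Section~3 defines congruences and systems of degrees. The two propositions are proved in Section~4 and the main theorem in Section~5. The last section gives consequences and examples. The proof is by contradiction, and gives no bound for the number of points or for their degrees.

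\section{Some history}

\subsection{ \ } The first results concern points of height zero. Ribet \cite{R} proved that the torsion of $A(\kc)$ is finite. Zarhin \cite{Z} determined when the torsion of $A(\kab)$ is finite. For an elliptic curve this happens exactly when there is no complex multiplication defined over $k$.

\subsection{ \ } Amoroso and Dvornicich \cite{AD}, then Amoroso and Zannier \cite{AZ}, bounded from below the height of the nonzero elements of an abelian extension that are not roots of unity. Baker \cite{Ba} and Silverman \cite{Si} obtained the analogue for elliptic curves. Baker and Silverman \cite{BS} then proved that $\hh(P)\geq c>0$ for all non-torsion $P\in A(\kab)$. The congruences of Lemma~3 below come from these papers. Recently Ferraguti and Pagano \cite{FP} combined such congruences with the equidistribution of pairs of conjugate small points, to treat the canonical heights of rational maps. All these results concern heights close to zero.

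\subsection{ \ } Bombieri and Zannier \cite{BZ} proved that an abelian extension of $k$ of finite exponent has only finitely many elements of bounded height. They also showed that primes of bounded local degree contribute additively to lower bounds for the height. Additive bounds of this kind are given in \cite{BP} for elliptic curves and in \cite{K} for abelian varieties. They do not apply to $\kc$ or $\kab$, where all local degrees are infinite.

Mello and Sha asked over which fields an elliptic curve $E$ has only finitely many points of bounded height (\cite{MS}, Question~1.7). For $E$ defined over $\Q$ they noted that this holds over cyclotomic fields ramified at finitely many primes, where the Mordell--Weil group is finitely generated. Extending a result of Dvornicich and Zannier \cite{DZ}, they also proved the finiteness of the points of $E(\Q^{\rm ab})$ whose coordinates are quotients of cyclotomic integers of bounded house. Their Conjecture~1.15 states that $E(\kab)$ always contains an infinite set of bounded height.

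\section{Preliminaries}

\subsection{ \ } An {\it arithmetic variety} is an integral scheme $X$, projective and flat over $\cO_k$. Let $r\geq 1$ be the dimension of its generic fibre $X_k$. By a {\it bundle} we mean a smooth hermitian $\Q$-line bundle on $X$, written additively. We use the same letter for its pull-back by a birational morphism. The height of $x\in X(\bar k)$ is
$$
h_D(x)=\widehat{\deg}(D|_{\overline{x}})/[k(x):k],
$$
where $\overline x$ is the closure of $x$. Let $\one$ be the trivial bundle with the constant metric for which $h_{\one}=1$. Then $\one\cdot D_1\cdots D_r$ is the intersection number over $k$ of the generic fibres $D_{i,k}$. A vertical Cartier divisor is given the trivial metric.

A bundle is {\it effective} if some multiple has a nonzero section of sup norm at most $1$. It is {\it big} if its arithmetic volume is positive. A big bundle is effective. An effective bundle has nonnegative intersection with any $r$ nef bundles. For ampleness we follow \cite{Y2}; an ample bundle $H$ is nef, $H_k$ is ample, and $\vol(H)=H^{r+1}$.

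\subsection{ \ } We shall use four known theorems.

\smallskip

\noindent (A) The volume is homogeneous of degree $r+1$, is a birational invariant, and does not decrease when an effective bundle is added. On a finite-dimensional $\Q$-vector space $V$ of bundles it extends to a continuous function on $V\otimes\R$ (Moriwaki \cite{M2}, \cite{M3}).

\smallskip

\noindent (B) If $D$ and $E$ are nef, then $\vol(D-E)\geq D^{r+1}-(r+1)D^r\cdot E$ (Yuan \cite{Y1}, Theorem~2.2; one passes from ample to nef by continuity).

\smallskip

\noindent (C) If $D$ is big and $\eta>0$, there are a birational morphism $X'\to X$ and an ample bundle $H$ on $X'$ such that $D-H$ is effective and $H^{r+1}>\vol(D)-\eta$ (Chen \cite{C1}; Yuan \cite{Y2}, Theorem~C).

\smallskip

\noindent (D) Suppose that $X$ is normal, $H$ is ample, and $M$ is a difference of nef bundles with $M_k\cdot H_k^{r-1}=0$. Then $M^2\cdot H^{r-1}\leq 0$. This is the Hodge index theorem of Faltings, Hriljac and Moriwaki \cite{M1}, in the form of \cite{YZ}, Theorem~1.3, applied over the field of constants of $X_k$.

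\subsection{ \ } The next lemma is a form of the approximation of height functionals used by Szachniewicz \cite{Sz}, which rests on Chen's work \cite{C2} on the derivative of the volume. We prove the version we need.

\medskip

\noindent {\bf Lemma 1.} {\it Assume that $X_k$ is smooth. Let $V$ be a finite-dimensional $\Q$-vector space of bundles containing $\one$ and a big bundle. Let $\lambda:V\to\R$ be a linear form, nonnegative on big bundles, with $\lambda(\one)=1$. Given $\eta>0$ and finitely many $E\in V$, there are a birational morphism $X'\to X$, with $X'$ normal, and an ample bundle $H$ on $X'$ such that each of these $E$ satisfies}
$$
\left|\frac{E\cdot H^r}{H_k^r}-\lambda(E)\right|\leq\eta .
$$

\noindent {\bf Proof.} Fix a norm on $V\otimes\R$ and a number $\delta>0$. By (A), the function
$$
D\mapsto \vol(D)\exp\bigl(-(r+1)(\lambda(D)+\delta\|D\|)\bigr)
$$
is continuous and not identically zero. It tends to zero at infinity, because $\vol(D)=O(\|D\|^{r+1})$ and $\lambda(D)\geq 0$ wherever $\vol(D)>0$. Let $D_0$ be a point where it is maximal, and put $v=\vol(D_0)>0$. For $E\in V$ and $t>0$ we have
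\begin{equation}\label{max}
\vol(D_0+tE)\leq v\exp\bigl((r+1)t(\lambda(E)+\delta\|E\|)\bigr).
\end{equation}

Choose big bundles $D_j\in V$ tending to $D_0$. By (C) there are ample bundles $H_j$, on varieties birational to $X$, with $D_j-H_j$ effective and $H_j^{r+1}\to v$. Write $E=E'-E''$ with $E'$ and $E''$ ample on $X$. Choose an ample $M$ on $X$ such that all the $M-D_j$ are nef. Any product of $r+1$ factors taken among $H_j$, $E'$, $E''$ lies between $0$ and the same product with $M$ in place of $H_j$. So these products are bounded independently of $j$. Applying (B) to $H_j+tE'$ and $tE''$, we find for rational $t\in(0,1]$ that
$$
\vol(D_j+tE)\geq\vol(H_j+tE)\geq H_j^{r+1}+(r+1)t\,E\cdot H_j^r-ct^2 ,
$$
with $c$ independent of $j$ and $t$. Let $j\to\infty$, compare with (\ref{max}), and then let $t\to 0$. This gives
$$
\limsup_j\, E\cdot H_j^r\leq v(\lambda(E)+\delta\|E\|).
$$
We apply this to $\pm E$ and to $\pm\one$, noting that $\one\cdot H_j^r=H_{j,k}^r$. For $\delta$ small and $j$ large, the pull-back of $H_j$ to the normalization has the required property. \qed

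\section{Definitions}

\subsection{ \ } Let $A$ be a nonzero abelian variety over $k$, and put $d=2\dim A$. The N\'eron--Tate heights of two symmetric ample line bundles are comparable, so we may work with a very ample one, $L$. Embed $A$ by $L$ in a projective space with coordinates $z_0,z_1,\ldots$, so that the origin is $(1:0:\cdots:0)$. Let $\cA$ be the closure of $A$ over $\cO_k$. We also write $L$ for $\cO(1)$ on $\cA$, and $\bar L$ for this line bundle with its Fubini--Study metric. It is nef, and $h_{\bar L}$ differs by a bounded function from the N\'eron--Tate height $\hh$. We put $|P|=\hh(P)^{1/2}$. This is a Galois invariant euclidean norm on $A(\bar k)\otimes\Q$.

Let $\cP$ be the set of odd primes $p$ which split completely in $k$ and above which $\cA$ is an abelian scheme. Chebotarev's theorem gives
\begin{equation}\label{div}
\sum_{p\in\cP}\frac{\log p}{p}=\infty .
\end{equation}
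For each $p\in\cP$ we choose one prime $\p$ of $k$ above $p$, and ``at $p$'' will mean ``at $\p$''. Let $A_p$ be the fibre of $\cA$ at $p$. Its Frobenius endomorphism $F$ raises the coordinates to the power $p$, so $F^*L=L^{\otimes p}$. By Weil's theorem, $F$ is annihilated by a monic polynomial
$$
\Pi_p(T)=\sum_{j=0}^d c_jT^j\in\Z[T]
$$
whose roots have absolute value $\sqrt p$. In particular
\begin{equation}\label{weil}
|c_j/c_0|\leq \binom dj p^{-j/2}.
\end{equation}

Let $I$ be a finite set and $B=A^I$, with projections $e_i:B\to A$. We identify $\Z^I$ with the group of homomorphisms $B\to A$ generated by the $e_i$. Thus $\theta\in\Q^I$ and $x\in B(\bar k)$ give an element $\theta x$ of $A(\bar k)\otimes\Q$. We put $B_p=A_p^I$.

\subsection{Definition 1.} A {\it congruence at} $p\in\cP$ is a homomorphism $\vp:B_p\to A_p$ of one of the two kinds below. It comes with a line bundle $N_\vp$ on $\cA^I$ over the local ring $\cO_\p$, and with a finite set of sections of $N_\vp$.

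\smallskip

\noindent i) {\it First kind}: $\vp\in\Z^I$ and $N_\vp=\vp^*L^{\otimes(p-1)}$. The sections are the $\vp^*z_a^{p-1}$ with $a\geq 1$.

\smallskip

\noindent ii) {\it Second kind}: $\vp=e_j-Fe_i$ and $N_\vp=e_j^*L\otimes e_i^*L^{\otimes p}$. The sections are the
$$
e_j^*z_a\cdot e_i^*z_b^p-e_j^*z_b\cdot e_i^*z_a^p .
$$

A point $x\in B(K)$, with $K$ finite over $k$, {\it satisfies} $\vp$ if these sections vanish at $x$ modulo $\p\cO_K$. When $B=A$ and $x$ satisfies the identity map, viewed as a congruence of the first kind, we say that $x$ is {\it near zero at} $p$. This condition involves all the primes of $K$ above $\p$, so it is Galois invariant.

\medskip

Let ${\mathfrak a}_\vp$ be the ideal on $\cA^I$ generated by $\p$ and by the local equations of the sections. Its zero set is the kernel of $\vp$ in $B_p$. Over $\cO_\p$, both $N_\vp$ and ${\mathfrak a}_\vp N_\vp$ are generated by their global sections.

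\subsection{Definition 2.} A {\it system of degrees} on $B$ consists of:

\smallskip

\noindent i) a nonnegative quadratic form $q$ on $\Q^I$, with $q(e_i)>0$ for all $i$;

\smallskip

\noindent ii) for each $p\in\cP$, a finite family of nonnegative quadratic forms $q_\Gamma$ on ${\rm Hom}(B_p,A_p)\otimes\Q$. We require that $q_\Gamma(F\xi)=p\,q_\Gamma(\xi)$, and that $q_p=\sum_\Gamma q_\Gamma$ agree with $q$ on $\Q^I$.

\medskip

Given such a system and a congruence $\vp$ at $p$, we put
$$
m(\xi,\vp)=\sum_{\Gamma:\ q_\Gamma(\vp)\neq 0}q_\Gamma(\xi).
$$
This is a nonnegative quadratic form in $\xi$. It is at most $q_p(\xi)$, and $m(\vp,\vp)=q_p(\vp)$. We also put
$$
\nu(\vp)=(p-1)\,q(\vp)\qquad\hbox{or}\qquad \nu(\vp)=q(e_j)+p\,q(e_i),
$$
according to whether $\vp$ is of the first or the second kind.

\section{Two inequalities}

\subsection{ \ } We call a sequence {\it wandering} if no value occurs in it infinitely often. Let $(x_n)$ be a sequence of bounded height in $B(\bar k)$, all of whose coordinates $(e_ix_n)$ are wandering. For $\theta\in\Q^I$ put
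$$
h(\theta)=\limsup_n\,\hh(\theta x_n).
$$

\noindent {\bf Proposition 1.} {\it Let $\Phi$ be a finite set of congruences satisfied by all the $x_n$, let $\Theta$ be a finite subset of $\Q^I$, and let $\ve>0$. There is a system of degrees on $B$ with the following property. If $\theta\in\Theta$, if the $\vp_p\in\Phi$ are congruences at distinct primes $p$, and if the $t_p\in[0,1]$ are rational, then}
\begin{equation}\label{main}
\sum_p\log p\,\Bigl(t_p\,m(\theta,\vp_p)-\frac{t_p^2}{2}\,\nu(\vp_p)\Bigr)\leq (h(\theta)+\ve)\,q(\theta).
\end{equation}

\noindent {\bf Proof.} Among the closed subsets of the $k$-scheme $B$ that contain $x_n$ for infinitely many $n$, choose a minimal one, $Y$, and keep only those $n$. Then $Y$ is irreducible, and every proper closed subset of $Y$ contains only finitely many terms of the sequence. No $e_i$ maps $Y$ to a closed point, so $Y$ has dimension $r\geq 1$.

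We may assume that $\Theta$ contains the $e_i$. Put $\eta=\ve/(2+\#\Phi)$. Choose an integer $\beta\geq 1$ such that $\beta\Theta\subset\Z^I$ and $|h_{\bar L}-\hh|\leq\beta^2\eta$ on $A(\bar k)$. Start from the closure of $Y$ in $\cA^I$, take the closure of a graph, blow up, and resolve the generic fibre. We obtain an arithmetic variety $X\to\cA^I$ such that:
\begin{itemize}
\item $X_k$ is smooth and maps birationally onto $Y$;
\item for $\theta\in\Theta$, the map $\beta\theta$ extends to a morphism $X\to\cA$;
\item for $\vp\in\Phi$, the ideal ${\mathfrak a}_\vp\cO_X$ defines a Cartier divisor $E_\vp$.
\end{itemize}
Let $X_p$ be the fibre of $X$ at $p$. For $\theta\in\Theta$ and for $\vp\in\Phi$ a congruence at $p$, put
$$
D_\theta=\beta^{-2}(\beta\theta)^*\bar L,\qquad U_\vp=X_p-E_\vp .
$$
The bundle $D_\theta$ is nef. Since $\p\subset{\mathfrak a}_\vp$, we have $0\leq U_\vp\leq X_p$.

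For $n$ large, $x_n$ lifts to $X$, and $|h_{D_\theta}(x_n)-\hh(\theta x_n)|\leq\eta$. The pull-back of ${\mathfrak a}_\vp$ by $x_n$ is the ideal generated by $\p$, so $h_{U_\vp}(x_n)=0$. Let $V$ be the span of $\one$, the $D_\theta$ and the $U_\vp$. After passing to a subsequence, $\lambda(D)=\lim h_D(x_n)$ exists for all $D\in V$. This form is nonnegative on effective bundles, because the divisor of a section contains only finitely many of the $x_n$. The bundle $\one+\sum_iD_{e_i}$ is nef with positive top self-intersection, hence big by (B). So Lemma~1 applies. Replace $X$ by the variety $X'$ it provides, and put
$$
\langle D,E\rangle=D\cdot E\cdot H^{r-1}/H_k^r .
$$
We then have
\begin{equation}\label{approx}
\langle D_\theta,H\rangle\leq h(\theta)+2\eta,\qquad \langle U_\vp,H\rangle\leq\eta .
\end{equation}

For $\xi\in\Z^I$ define $q(\xi)=\xi^*L\cdot H_k^{r-1}/H_k^r$, computed on $X_k$. If $\Gamma$ is an irreducible component of $X_p$, of multiplicity $\mu_\Gamma$, and $\xi\in{\rm Hom}(B_p,A_p)$, define
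$$
q_\Gamma(\xi)=\mu_\Gamma\deg\bigl(\xi^*L\cdot H^{r-1}|_\Gamma\bigr)/H_k^r .
$$
These functions are quadratic by the theorem of the cube, and nonnegative because $L$ and $H$ are nef. We have $q(e_i)>0$, since $H_k$ is ample and $e_i$ is not constant on $Y$. The relation $q_\Gamma(F\xi)=p\,q_\Gamma(\xi)$ comes from $F^*L=L^{\otimes p}$, and the $q_\Gamma$ add up to $q$ on $\Q^I$ by flatness. So we have a system of degrees.

Let $\vp\in\Phi$ be a congruence at $p$. If $q_\Gamma(\vp)\neq 0$, then $\vp$ is not constant on $\Gamma$. Hence $\Gamma$ is not contained in $E_\vp$, and it has multiplicity $\mu_\Gamma$ in $U_\vp$. Therefore
\begin{equation}\label{mass}
\langle U_\vp,D_\theta\rangle\geq m(\theta,\vp)\log p .
\end{equation}
Intersection numbers with a divisor supported in $X_p$ depend only on the restrictions of the other factors to $X_p$. On this fibre $N_\vp$ and $N_\vp(-E_\vp)$ are generated by global sections, and $\cO(X_p)$ is trivial. It follows that
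\begin{equation}\label{energy}
-\langle U_\vp,U_\vp\rangle=\langle U_\vp,E_\vp\rangle\leq\langle U_\vp,N_\vp\rangle\leq\langle X_p,N_\vp\rangle=\nu(\vp)\log p .
\end{equation}

Now write $U_p=U_{\vp_p}$ and consider
$$
M=D_\theta-q(\theta)H+\sum_pt_pU_p .
$$
We have $M_k\cdot H_k^{r-1}=0$, so $\langle M,M\rangle\leq 0$ by (D). The numbers $\langle D_\theta,D_\theta\rangle$ and $\langle H,H\rangle$ are nonnegative, and the $U_p$ have disjoint supports. Expanding $\langle M,M\rangle$ thus gives
$$
\sum_p\Bigl(t_p\langle U_p,D_\theta\rangle+\frac{t_p^2}{2}\langle U_p,U_p\rangle\Bigr)\leq q(\theta)\Bigl(\langle D_\theta,H\rangle+\sum_pt_p\langle U_p,H\rangle\Bigr).
$$
Together with (\ref{approx}), (\ref{mass}) and (\ref{energy}), this proves (\ref{main}). \qed

\subsection{ \ } Fix once and for all a prime $\ell\in\cP$, and put
$$
\gamma=\frac{\log\ell}{72(\ell-1)} .
$$

\noindent {\bf Proposition 2.} {\it In the situation of Proposition~$1$, let $\vp\in\Phi$ be a congruence of the first kind at $\ell$, with $q(\vp)>0$. If $\theta\in\Theta$ satisfies $q(\theta-\vp)\leq q(\vp)/4$, then $h(\theta)+\ve\geq\gamma$.}

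\medskip

\noindent {\bf Proof.} The triangle inequality, for the forms $m(\cdot,\vp)$ and $q$, gives
$$
m(\theta,\vp)\geq\tfrac14\,q(\vp),\qquad q(\theta)\leq\tfrac94\,q(\vp).
$$
Apply (\ref{main}) to the single congruence $\vp$, with $t=1/(4(\ell-1))$. Its left-hand side is at least $q(\vp)\log\ell/(32(\ell-1))$, and the result follows. \qed

\section{The finiteness theorem}

\subsection{Theorem 1.} {\it Let $A$ be an abelian variety over a number field $k$, and let $c$ be a real number. The points $P\in A(\kab)$ with $\hh(P)\leq c$ lie in finitely many classes modulo torsion.}

\medskip

The proof occupies the rest of this section. We put $\cG={\rm Gal}(\kab/k)$.

\subsection{ \ } We first remove the torsion. By a theorem of Serre (\cite{Se}; \cite{W}, Th\'eor\`eme~3), there is an integer $s\geq 1$ such that, for every $u\in\widehat\Z^*$, some element of ${\rm Gal}(\bar k/k)$ acts on the torsion of $A(\bar k)$ as multiplication by $u^s$. Let $\sigma$ act as $2^s$ on the points of odd order and as $3^s$ on those of $2$-power order. Put
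$$
\omega=(\sigma-2^s)(\sigma-3^s),\qquad \Lambda=\omega A(\kab).
$$

\noindent {\bf Lemma 2.} {\it The group $\Lambda$ is a torsion-free $\cG$-submodule of $A(\kab)$. To prove Theorem~$1$, it suffices to show that every subset of $\Lambda$ of bounded height is finite.}

\medskip

\noindent {\bf Proof.} The operator $\omega$ commutes with $\cG$ and kills all torsion points. Since $\sigma$ is an isometry,
$$
|P|\leq|\omega P|\leq(2^s+1)(3^s+1)|P| .
$$
So if $\omega P$ is torsion, then $P$ is torsion and $\omega P=0$. Thus $\Lambda$ is torsion-free, and $\omega$ identifies $A(\kab)$ modulo torsion with $\Lambda$. It sends sets of bounded height to sets of bounded height. \qed

\subsection{ \ } The following congruences are essentially those of \cite{AD}, \cite{AZ} and \cite{BS}. Put $C=(1+\sqrt\ell)^d$.

\medskip

\noindent {\bf Lemma 3.} {\it Let $K$ be a finite abelian extension of $k$, and let $p\in\cP$.}

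\smallskip

\noindent i) {\it Suppose that $K$ is unramified at $p$, with Frobenius element $\sigma_p$. For every $P\in A(K)$, the pair $(P,\sigma_pP)$ satisfies $e_2-Fe_1$, and $\Pi_p(\sigma_p)P$ is near zero at $p$.}

\smallskip

\noindent ii) {\it Suppose that $K$ is ramified at $p$. There is an element $\tau\neq 1$ of ${\rm Gal}(K/k)$, with $\tau^{p(p-1)}=1$, such that $P-\tau P$ is near zero at $p$ for every $P\in A(K)$.}

\smallskip

\noindent iii) {\it For every nonzero $R\in\Lambda$ there is an $\alpha\in\Z[\cG]$ such that $\alpha R$ is nonzero and near zero at $\ell$, and $|\alpha P|\leq C|P|$ for all $P\in\Lambda\otimes\Q$.}

\medskip

\noindent {\bf Preliminary remark and proof.} As $K/k$ is abelian, it is enough to check i) and ii) at one prime ${\mathfrak P}$ of $K$ above $\p$. The other primes are then dealt with by replacing $P$ by its conjugates.

In case i), $\sigma_p$ acts as the $p$-th power modulo ${\mathfrak P}$, and $p$ is a uniformizer at ${\mathfrak P}$. This gives the first assertion, and the second follows from $\Pi_p(F)=0$.

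In case ii), the local Kronecker--Weber theorem embeds $K_{\mathfrak P}$ in a field $K'=\Q_p(\zeta_f,\zeta_{p^a})$ with $f$ prime to $p$. Take $a$ minimal; then $a\geq 1$. The Galois group of $K'$ over $\Q_p(\zeta_f,\zeta_{p^{a-1}})$ is cyclic of order $p$ or $p-1$. Let $\tau$ be a generator. By the minimality of $a$, it is nontrivial on $K$. It acts trivially on $\cO_{K'}=\Z_p[\zeta_f,\zeta_{p^a}]$ modulo $1-\zeta_p$. Hence $P-\tau P$ reduces to the origin modulo $1-\zeta_p$. Since $(1-\zeta_p)^{p-1}$ is divisible by $p$, this proves ii).

For iii), take $K=k(R)$ and $p=\ell$, and lift $\sigma_\ell$ or $\tau$ to $\cG$. In the unramified case let $\alpha=\Pi_\ell(\sigma_\ell)$. Factoring $\Pi_\ell$ over the complex numbers shows that
$$
(\sqrt\ell-1)^d|P|\leq|\alpha P|\leq C|P| .
$$
In the ramified case let $\alpha=1-\tau$. Its norm is at most $2\leq C$, and $\alpha R\neq 0$ because $R$ generates $K$. \qed

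\subsection{ \ } Suppose from now on that $\Lambda$ contains an infinite set of bounded height. Write $\kab$ as the union of an increasing sequence of number fields $k_n\supset k$. By Northcott's theorem, our set contains a point $P'_n$ which is not defined over $k_n$. Choose $\rho_n\in{\rm Gal}(\kab/k_n)$ moving $P'_n$, and put
$$
P_n=(1-\rho_n)P'_n\neq 0,\qquad \Lambda_n=\Z[\cG]P_n .
$$
The heights $\hh(P_n)$ are bounded by a number $h_0$. We fix a rational number $h_1\geq 4C^2h_0+1$.

No nonzero point $R$ of $\Lambda_n$ is defined over $k_n$. Indeed, if $\rho_n^a$ fixes $P'_n$, with $a\geq 1$, then $1+\rho_n+\cdots+\rho_n^{a-1}$ kills $\Lambda_n$. If $\rho_n$ fixes $R$ we get $aR=0$, and so $R=0$. Consequently {\it every sequence of nonzero points $R_n\in\Lambda_n$ is wandering}.

By a diagonal argument we may assume that each $p\in\cP$ is either ramified in $k(P_n)$ for all large $n$, or unramified in $k(P_n)$ for all large $n$. This splits $\cP-\{\ell\}$ into two sets $\cP_{\rm ram}$ and $\cP_{\rm un}$. We shall show that $\sum(\log p)/p$ converges over each of them, contradicting (\ref{div}). Once a finite set of primes has been chosen, we discard finitely many $n$ without comment.

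\subsection{ \ } We begin with the ramified primes. Let $S$ be a finite subset of $\cP_{\rm ram}$, and let
$$
G=\prod_{p\in S}\Z/p(p-1)\Z ,
$$
written multiplicatively, with generators $\tau_p$. For each $n$, let $\tau_p$ act on $\Lambda_n$ through the element given by Lemma~3~ii) for $K=k(P_n)$. Then $(1-\tau_p)R$ is near zero at $p$ for all $R\in\Lambda_n$, and $(1-\tau_p)P_n\neq 0$.

Choose rational numbers $v_p$ with $(\log p)/p\leq v_p\leq(\log p)/(p-1)$. Put $W=32h_1$, and define in $\Q[G]$
$$
\Delta=\sum_{p\in S}v_p(1-\tau_p)(1-\tau_p^{-1}),\qquad \theta=W(W+\Delta)^{-1}.
$$
For a character $\chi$ of $G$, let
$$
w=\chi(\Delta)=\sum_{p\in S}v_p|1-\chi(\tau_p)|^2\geq 0 .
$$
Then $\chi(\theta)=W/(W+w)$. Since $(W+w)^2\geq 4Ww$, we have
$$
|\chi(1-\theta)|^2\leq \frac{w}{4W},\qquad |\chi(\theta)|^2w\leq\frac W4 .
$$
Any nonnegative $G$-invariant quadratic form $b$ on $\Q[G]$ can be written $b(\xi)=\sum_\chi b_\chi|\chi(\xi)|^2$ with $b_\chi\geq 0$. Such a form therefore satisfies
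\begin{equation}\label{f1}
b(1-\theta)\leq\frac1{4W}\sum_{p\in S}v_p\,b(1-\tau_p)
\end{equation}
and
\begin{equation}\label{f2}
\sum_{p\in S}v_p\,b\bigl(\theta(1-\tau_p)\bigr)\leq\frac W4\,b(1).
\end{equation}

\noindent {\bf Lemma 4.} {\it Let $Q_n\in\Lambda_n$ be nonzero points, near zero at $\ell$, with $\hh(Q_n)\leq h_1-1$. Then $\limsup\hh(\theta Q_n)\geq\gamma$.}

\medskip

\noindent {\bf Proof.} Take $I=G$ and $x_n=(gQ_n)_{g\in G}$. Identify $\Q^I$ with $\Q[G]$, so that $\xi x_n=\xi Q_n$. The points $x_n$ satisfy the following congruences of the first kind: $g$ at $\ell$, and $\vp_{g,p}=g(1-\tau_p)$ at $p\in S$. Apply Proposition~1 to these congruences, with $\Theta=G\cup G\theta$ and $0<\ve\leq 1$. Put
$$
\bar q(\xi)=\sum_{g\in G}q(g\xi).
$$

For each $g$ we use (\ref{main}) twice for the element $g\in\Theta$, with $t_p=1/(4(p-1))$. The first time we take the congruences $\vp_{g,p}$, and the second time the congruences $\vp_{g\tau_p^{-1},p}$. Adding these inequalities over all $g$, and reindexing the second family, we get
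$$
\sum_{p\in S}\frac{\log p}{p-1}\sum_{g\in G}\left(\frac{m(g,\vp_{g,p})+m(g\tau_p,\vp_{g,p})}{4}-\frac{q(\vp_{g,p})}{16}\right)\leq 2h_1\,\bar q(1).
$$
Since $\vp_{g,p}=g-g\tau_p$, we have
$$
q(\vp_{g,p})=m(\vp_{g,p},\vp_{g,p})\leq 2m(g,\vp_{g,p})+2m(g\tau_p,\vp_{g,p}).
$$
So each term in brackets is at least $q(\vp_{g,p})/16$, and
$$
\sum_{p\in S}v_p\,\bar q(1-\tau_p)\leq 32h_1\,\bar q(1)=W\bar q(1).
$$
The form $\bar q$ is $G$-invariant, so (\ref{f1}) gives $\bar q(1-\theta)\leq\bar q(1)/4$. Hence $q(g-g\theta)\leq q(g)/4$ for at least one $g$. Proposition~2 gives $h(g\theta)+\ve\geq\gamma$. But $h(g\theta)=\limsup\hh(\theta Q_n)$, and $\ve$ is arbitrarily small. \qed

\medskip

Pass to a subsequence along which $\hh(\theta(1-\tau_p)P_n)$ has a limit $y_p$ for each $p\in S$. Fix $p\in S$. Lemma~3~iii), applied to $R=(1-\tau_p)P_n$, provides nonzero points $Q_n=\alpha_n(1-\tau_p)P_n$ which are near zero at $\ell$ and have height at most $4C^2h_0\leq h_1-1$. As $\alpha_n$ commutes with $\theta$, we have
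$$
|\theta Q_n|\leq C\,|\theta(1-\tau_p)P_n| .
$$
So Lemma~4 gives $C^2y_p\geq\gamma$. On the other hand (\ref{f2}), applied to $b(\xi)=\hh(\xi P_n)$, gives $\sum v_py_p\leq Wh_0/4$. Therefore
$$
\sum_{p\in S}\frac{\log p}p\leq\frac{8C^2h_0h_1}{\gamma}.
$$
This bound does not depend on $S$, so the series converges over $\cP_{\rm ram}$.

\subsection{ \ } Suppose now that the series diverges over $\cP_{\rm un}$. Choose a rational number $\delta\in(0,1/3]$ so small that $\kappa=\bigl((6+4d)2^d\delta\bigr)^{1/2}$ satisfies $2^dd\kappa\leq 1/2$. Then choose a finite set $S\subset\cP_{\rm un}$ such that
\begin{equation}\label{S1}
\sum_{p\in S}\frac{\log p}p\geq\frac{2h_1}{\delta^2},
\end{equation}
and such that every $p\in S$ satisfies
\begin{equation}\label{S2}
\log p\geq\frac{2h_1}{\delta^2},\qquad \bigl((1+p^{-1/2})^d-1\bigr)^2h_1<\frac\gamma2 .
\end{equation}
Lemma~3~iii) gives nonzero points $Q_n\in\Lambda_n$, near zero at $\ell$, of height at most $h_1-1$. Let $\sigma_p$ be the Frobenius element at $p\in S$ in ${\rm Gal}(k(P_n)/k)$. Put
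$$
I=\{0,\ldots,d\}^S,\qquad x_n=\Bigl(\prod_{p\in S}\sigma_p^{a_p}\,Q_n\Bigr)_{a\in I},
$$
and write $1_p$ for the unit vector of index $p$. The points $x_n$ satisfy each $e_a$ at $\ell$. By Lemma~3~i), they also satisfy the congruences
$$
\vp_{a,p}=e_{a+1_p}-Fe_a\qquad(p\in S,\ a_p<d).
$$
Let $\Theta$ consist of the $e_a$ and of the elements
$$
\theta_{a,p}=-\sum_{j=1}^d\frac{c_j}{c_0}\,e_{a+j1_p}\qquad(p\in S,\ a_p=0),
$$
where the $c_j$ are the coefficients of $\Pi_p$. By (\ref{weil}) and (\ref{S2}),
\begin{equation}\label{small}
h(\theta_{a,p})<\gamma/2 .
\end{equation}
Apply Proposition~1 with $\ve=\min(1,\gamma/2)$. We shall find $a$ and $p$ with $q(e_a-\theta_{a,p})\leq q(e_a)/4$. By Proposition~2 this contradicts (\ref{small}).

\subsubsection{ \ } For $a_p<d$ put
$$
q_a=q(e_a),\qquad b_{a,p}=m(e_a,\vp_{a,p}),\qquad b'_{a,p}=m(e_{a+1_p},\vp_{a,p}),
$$
and $\nu=\nu(\vp_{a,p})=q_{a+1_p}+pq_a$. Use (\ref{main}) for $e_{a+1_p}$ and the single congruence $\vp_{a,p}$, with $t=\delta$. This gives
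$$
\log p\,\bigl(\delta\,b'_{a,p}-\delta^2\nu/2\bigr)\leq h_1q_{a+1_p}\leq h_1\nu ,
$$
so $b'_{a,p}\leq\delta\nu$ by (\ref{S2}). Whenever $q_\Gamma(\vp_{a,p})=0$ we have $q_\Gamma(e_{a+1_p})=p\,q_\Gamma(e_a)$. Hence
$$
q_{a+1_p}=b'_{a,p}+p(q_a-b_{a,p})\leq\delta\nu+pq_a .
$$
Since $\delta\leq 1/3$, it follows that
\begin{equation}\label{growth}
q_{a+1_p}\leq 2pq_a,\qquad \nu\leq 3pq_a,\qquad b'_{a,p}\leq 3\delta pq_a .
\end{equation}

\subsubsection{ \ } Let $J=\{0,\ldots,d-1\}^S$. For $a\in J$, use (\ref{main}) for $e_a$ and all the $\vp_{a,p}$, with $t_p=\delta/p$. By (\ref{growth}) and (\ref{S1}),
$$
\sum_{p\in S}\frac{\log p}p\,\frac{b_{a,p}}{q_a}\leq\frac{h_1}\delta+\frac{3\delta}2\sum_{p\in S}\frac{\log p}p\leq 2\delta\sum_{p\in S}\frac{\log p}p .
$$
Averaging over $J$, we find a prime $p\in S$ for which the mean of $b_{a,p}/q_a$ is at most $2\delta$. The set $J$ is a disjoint union of segments $\{a+i1_p:0\leq i<d\}$ with $a_p=0$. On one of these segments the mean is at most $2\delta$, so each of its $d$ terms is at most $2d\delta$. We fix this $a$ and this $p$, and write $f_i=e_{a+i1_p}$ for $0\leq i\leq d$.

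\subsubsection{ \ } Consider the seminorm $\|\xi\|=q_p(\xi)^{1/2}$ on ${\rm Hom}(B_p,A_p)\otimes\Q$. It satisfies $\|F\xi\|=\sqrt p\,\|\xi\|$. For $0\leq i<d$, the choice just made and (\ref{growth}) give
$$
\|f_{i+1}-Ff_i\|^2\leq 2b'_{a+i1_p,\,p}+2p\,b_{a+i1_p,\,p}\leq(6+4d)\,\delta\,p\,q(f_i)\leq\kappa^2p^{i+1}\|f_0\|^2 .
$$
Since $f_j-F^jf_0=\sum_{i<j}F^{j-1-i}(f_{i+1}-Ff_i)$, we get
$$
\|f_j-F^jf_0\|\leq d\kappa\,p^{j/2}\|f_0\|\qquad(0\leq j\leq d).
$$
Finally, the relation $\Pi_p(F)=0$ shows that
$$
f_0-\theta_{a,p}=\sum_{j=0}^d\frac{c_j}{c_0}\,f_j=\sum_{j=0}^d\frac{c_j}{c_0}\,(f_j-F^jf_0).
$$
By (\ref{weil}), therefore,
$$
\|f_0-\theta_{a,p}\|\leq 2^dd\kappa\,\|f_0\|\leq\tfrac12\|f_0\| .
$$
Both $f_0=e_a$ and $\theta_{a,p}$ lie in $\Q^I$, where $q_p=q$. So $q(e_a-\theta_{a,p})\leq q(e_a)/4$, which is the contradiction we were seeking.

The series thus converges over $\cP_{\rm un}$ as well as over $\cP_{\rm ram}$. This contradicts (\ref{div}) and proves Theorem~1. \qed

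\section{Consequences and examples}

\subsection{Theorem 2.} i) {\it An abelian variety over $k$ has only finitely many points of bounded height over $\kc$.}

\smallskip

\noindent ii) {\it An elliptic curve over $k$ has only finitely many points of bounded height over $\kab$ if and only if it has no complex multiplication defined over $k$.}

\smallskip

\noindent iii) {\it Let $V$ be a smooth, projective, geometrically connected variety over $k$ with $H^1(V,\cO_V)\neq 0$. A subset of $V(\kc)$ of bounded height is not Zariski dense. In particular it is finite if $V$ is a curve of genus at least one.}

\medskip

\noindent {\bf Proof.} Statements i) and ii) follow from Theorem~1 and the theorems of Ribet and Zarhin recalled in 1.1, since torsion points have height zero. For iii) we may enlarge $k$ so that $V$ has a rational point. The Albanese morphism of $V$ is then defined over $k$, and it is not constant. It sends a set of bounded height to a set of bounded height, which is finite by i). So the given set lies in finitely many fibres. \qed

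\subsection{Examples.}

\subsubsection{ \ } Every elliptic curve over $\Q$ has only finitely many points of bounded height over $\Q^{\rm ab}$, by Theorem~2~i). Each of these curves is therefore a counterexample to Conjecture~1.15 of \cite{MS}.

\subsubsection{ \ } Let $f\in k[x]$ be a square-free polynomial of degree at least three. By Theorem~2~iii), only finitely many $x\in\kc$ of bounded height make $f(x)$ a square in $\kc$. This applies to roots of unity and to quotients of cyclotomic integers of bounded house, as in 1.3. It also applies to the preperiodic points of any rational map of degree at least two.

\subsection{Remarks.}

\subsubsection{ \ } Theorem~1 has no analogue for the multiplicative group, since the numbers $1+\zeta$ lie in infinitely many classes modulo roots of unity. Nor can one allow points of bounded degree in Theorem~2~i). On an elliptic curve over $\Q$, the infinitely many points whose abscissa is a root of unity have bounded height, and they have degree at most two over $\Q^{\rm ab}$.

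\subsubsection{ \ } Theorem~1 implies the existence of the lower bound of \cite{BS}, but gives no value for it. It also shows that $\hh(P)$ tends to infinity with $[k(P):k]$ for $P\in A(\kc)$. The passage to the Zariski closure in Proposition~1 loses all information about the rate.

\medskip

\noindent {\bf Question.} {\it Is there an explicit function of $[k(P):k]$, tending to infinity, which bounds $\hh(P)$ from below for all $P\in A(\kc)$?}

\end{document}
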